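\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\comm}{Comm}

\numberwithin{equation}{section}

\title[Short proofs of bounds on unitriangular conjugacy classes]{Short proofs of upper bounds on the number of conjugacy classes in unitriangular groups}
\author{Claude}
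\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Soffer's upper bound on the number of conjugacy classes in the unitriangular group $U_n(q)$, with the constant $7/44$ lowered to $3/20$.
By a second argument, we show that this number is $q^{n^2/12+O(n^{3/2})}$, which confirms a conjecture of Soffer.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{unitriangular group} $U_n(q)$ consists of the unipotent upper-triangular $n\times n$ matrices over the finite field $\F_q$.
Write $\kk(U_n(q))$ for its number of conjugacy classes.
Higman \cite{Hig} studied this number in his work on the enumeration of $p$-groups, and placed it between $q^{\frac{n^2}{12}(1+o(1))}$ and $q^{\frac{n^2}{4}(1+o(1))}$.
Vera-L\'opez and Arregi \cite{VA92} replaced $\frac14$ by $\frac16$.
The best upper bound to date is the following \cite[Theorem~1.2]{Sof}, in which $p(n)$ is the number of partitions of $n$.

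\begin{thm}[Soffer]\label{thm:soffer}
For all $n\ge1$ and all prime powers $q$,
\[\kk(U_n(q))\le p(n)^2\,n!\ q^{\frac{7}{44}n^2+\frac n2}.\]
\end{thm}

Soffer's argument actually gives the constant $0.15886\ldots$, slightly less than $\frac{7}{44}$ \cite[Theorem~5.9]{Sof}.
Our main purpose is to give a short proof of the following statement, which implies both versions for every $n$ and $q$.

\begin{thm}\label{thm:main}
For all $n\ge1$ and all prime powers $q$,
\[\kk(U_n(q))\le p(n)\,n!\ q^{\frac{3}{20}n^2+\frac n2}.\]
\end{thm}

We keep Soffer's plan.
Commuting pairs $(A,B)$ are sorted by their Jordan types, and are counted either through the centralizer of $A$ or by forgetting that they commute.
In \cite{Sof} this plan has two long steps, and we remove both.
The first is an estimate for the centralizer, obtained from an explicit conjugation algorithm and a calculus of gap arrays.
We observe that exactly the same estimate follows from Lagrange's theorem: a centralizer in $U_n(q)$ is a subgroup of $q$-power order in the corresponding centralizer in $\GL_n(q)$.
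The second is an optimization over decreasing sequences in $\ell^1$.
We replace it with a two-line inequality for the multiplicities of the parts of a partition.
The whole proof is in Section~\ref{sec:proof}.

In Section~\ref{sec:sharp}, which is not needed for Theorem~\ref{thm:main}, we use a different centralizer estimate to find the true exponent.
Put $\nu(n):=\floor{n(n+6)/12}$.

\begin{thm}\label{thm:sharp}
For all $n\ge1$ and all prime powers $q$,
\[\kk(U_n(q))\le n\sqrt{p(n)\,n!}\ \ q^{\nu(n)+2n^{3/2}/\sqrt{q-1}}.\]
\end{thm}

Vera-L\'opez and Arregi \cite[Theorem~12]{VA03} proved the lower bound
\[\kk(U_n(q))\ge(q-1)^{\floor{2n/3}}\,q^{\nu(n)-\floor{2n/3}}\]
(see also \cite[\S1]{Lim2}).
The right-hand side is at least $2^{-n}q^{\nu(n)}$, so we obtain:

\begin{cor}\label{cor:sharp}
We have $\kk(U_n(q))=q^{\frac{n^2}{12}+O(n^{3/2})}$, uniformly in $q$.
For fixed~$n$, the ratio $\kk(U_n(q))/q^{\nu(n)}$ stays between two positive constants.
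\end{cor}

The first assertion proves \cite[Conjecture~7.1]{Sof}.
The second confirms the exponent in a recent conjecture of Lim \cite[Conjecture~1.5]{Lim1}.

\section{Basic Definitions and Notation}\label{sec:notation}

\subsection{Algebra}
We fix $q$ and drop it from the notation.
Let $\U_n$ be the algebra of strictly upper-triangular $n\times n$ matrices, so that $U_n=1+\U_n$.
Write $C_\U(A)$ for the space of matrices in $\U_n$ that commute with $A$, and $\comm(\U_n)$ for the set of ordered commuting pairs in $\U_n$.
Burnside's lemma gives
\begin{equation}\label{eq:burnside}
\kk(U_n)=q^{-\binom n2}\abs{\comm(\U_n)}.
\end{equation}

\subsection{Partitions}
Let $\lambda=(\lambda_1\ge\dots\ge\lambda_\ell)$ be a partition of $n$ with $m_a$ parts equal to $a$.
The $k$th column of its diagram has length $\lambda'_k=\sum_{a\ge k}m_a$.
Hence
\begin{equation}\label{eq:mult}
n=\sum_a a\,m_a,\qquad \|\lambda'\|^2:=\sum_k(\lambda'_k)^2=\sum_{a,b}\min\{a,b\}\,m_am_b.
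\end{equation}
We also use
\[\n(\lambda):=\sum_i(i-1)\lambda_i=\sum_k\binom{\lambda'_k}{2}=\frac{\|\lambda'\|^2-n}{2}.\]

Let $f^\lambda$ be the number of standard Young tableaux of shape $\lambda$.
It is the sum of the $f^\mu$ over the partitions $\mu$ obtained by deleting one cell from $\lambda$.
The identity $\sum_{\lambda\vdash n}(f^\lambda)^2=n!$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:tableaux}
\Big(\sum_{\lambda\vdash n}f^\lambda\Big)^2\le p(n)\,n!.
\end{equation}

\subsection{Jordan canonical forms}
A nilpotent matrix $A$ has \emph{shape} $\lambda$ if its Jordan blocks have sizes $\lambda_1,\dots,\lambda_\ell$.
Equivalently, $\lambda'_k=\rank A^{k-1}-\rank A^k$ for all $k\ge1$.
We need the classical formula for the order of the centralizer of such a matrix in $\GL_n(q)$ \cite[Chapter~II, (1.6)]{Mac}:
\begin{equation}\label{eq:gl}
\abs{C_{\GL}(A)}=q^{\|\lambda'\|^2-\sum_a\binom{m_a+1}{2}}\ \prod_a\prod_{j=1}^{m_a}(q^j-1).
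\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Matrices of a given shape}
Let $F_\lambda$ be the number of matrices of shape $\lambda$ in~$\U_n$.
The following bound is known, and Soffer takes it from Yip \cite{Yip}.
We include the usual proof, which adds one column at a time as in \cite{Bor}.

\begin{lem}\label{lem:count}
For every $\lambda\vdash n$, we have $F_\lambda\le f^\lambda q^{\binom n2-\n(\lambda)}=f^\lambda q^{\frac12(n^2-\|\lambda'\|^2)}$.
\end{lem}

\begin{proof}
The case $n=1$ is clear.
For $n>1$, write $A=\left(\begin{smallmatrix}A_0&v\\0&0\end{smallmatrix}\right)$, where $A_0\in\U_{n-1}$ has shape $\mu$.
For $k\ge1$, the difference $\rank A^k-\rank A_0^k$ is $0$ if $v$ lies in
\[W_k:=\{v\in\F_q^{n-1} : A_0^{k-1}v\in\im A_0^k\},\]
and is $1$ otherwise.
The spaces $W_k$ increase with $k$, and $W_k$ has codimension $\mu'_k$.
If $W_k$ is the first of them to contain $v$, then the shape $\lambda$ of $A$ is obtained by adding a cell to column $k$ of $\mu$, and so $\n(\lambda)=\n(\mu)+\mu'_k$.
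Thus, given $A_0$ and $\lambda$, there are at most $\abs{W_k}=q^{n-1+\n(\mu)-\n(\lambda)}$ choices for $v$.
By induction,
\[F_\lambda\le\sum_\mu f^\mu q^{\binom{n-1}{2}-\n(\mu)}\,q^{n-1+\n(\mu)-\n(\lambda)}=f^\lambda q^{\binom n2-\n(\lambda)},\]
where $\mu$ runs over the partitions obtained by deleting one cell from $\lambda$.
\end{proof}

\subsection{Bounds on centralizers}

\begin{lem}\label{lem:cent}
If $A\in\U_n$ has shape $\lambda$, then $\dim C_\U(A)\le\frac34\|\lambda'\|^2+\frac1{16}n^2$.
\end{lem}

\begin{proof}
The group $1+C_\U(A)=U_n\cap C_{\GL}(A)$ has order $q^{\dim C_\U(A)}$, which divides $\abs{C_{\GL}(A)}$ by Lagrange's theorem.
The double product in \eqref{eq:gl} is prime to $q$, so
\begin{equation}\label{eq:lagrange}
\dim C_\U(A)\le\|\lambda'\|^2-\sum_a\binom{m_a+1}{2}\le\|\lambda'\|^2-\frac12\sum_a m_a^2.
\end{equation}
By \eqref{eq:mult}, we have $4\|\lambda'\|^2-n^2=\sum_{a,b}\min\{a,b\}\,(4-\max\{a,b\})\,m_am_b$.
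Only the terms with $a,b\le3$ can be positive.
Keeping these and using $2xy\le x^2+y^2$, we get
\[4\|\lambda'\|^2-n^2\le 3m_1^2+4m_2^2+3m_3^2+4m_1m_2+4m_2m_3+2m_1m_3\le8\sum_a m_a^2.\]
Substituting this into \eqref{eq:lagrange} proves the lemma.
\end{proof}

\subsection{Bounds on $\kk(U_n)$}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N_{\lambda,\mu}$ count the pairs $(A,B)\in\comm(\U_n)$ in which $A$ has shape $\lambda$ and $B$ has shape $\mu$.
We claim that
\[N_{\lambda,\mu}\le f^\lambda f^\mu q^{\frac{13}{20}n^2}.\]
By symmetry, we may assume $\|\lambda'\|\le\|\mu'\|$.
If $\|\lambda'\|^2\ge\frac7{20}n^2$, then Lemma~\ref{lem:count} gives
\[N_{\lambda,\mu}\le F_\lambda F_\mu\le f^\lambda f^\mu q^{n^2-\|\lambda'\|^2}\le f^\lambda f^\mu q^{\frac{13}{20}n^2}.\]
If $\|\lambda'\|^2\le\frac7{20}n^2$, then Lemmas~\ref{lem:count} and~\ref{lem:cent} give
\[N_{\lambda,\mu}\le F_\lambda\, q^{\frac34\|\lambda'\|^2+\frac1{16}n^2}\le f^\lambda q^{\frac9{16}n^2+\frac14\|\lambda'\|^2}\le f^\lambda q^{\frac{13}{20}n^2}.\]
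This proves the claim.
Summing over $\lambda$ and $\mu$ and applying \eqref{eq:burnside} and \eqref{eq:tableaux}, we conclude that
\[\kk(U_n)\le p(n)\,n!\ q^{\frac{13}{20}n^2-\binom n2}=p(n)\,n!\ q^{\frac3{20}n^2+\frac n2}.\qedhere\]
\end{proof}

\section{The sharp exponent}\label{sec:sharp}

\subsection{Overview}
We now turn to Theorem~\ref{thm:sharp}.
The two matrices in a commuting pair play the same role, and this will let us concentrate on matrices $A$ that commute with nothing in $\U_n$ of much larger rank.
For such $A$ we have a better centralizer estimate.

\begin{prop}\label{prop:rank}
Let $A$ be a nilpotent matrix of shape $\lambda\vdash n$, and let $s\ge0$ be an integer.
Let $C$ be a linear space of matrices containing $A$.
Suppose that every element of $C$ commutes with $A$ and has rank at most $\rank A+s$.
Then
\[\dim C\le\n(\lambda)+\nu(n)+sn.\]
\end{prop}

This is a relative of Flanders' theorem on spaces of matrices of bounded rank~\cite{Fla}.
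Our proof adapts Meshulam's method of leading entries \cite{Mes} to matrices of power series.
We fix $A$, $C$ and $s$ as in the proposition, and let $\ell=n-\rank A$ be the number of parts of $\lambda$.

\subsection{Leading entries}
Let $R=\F_q[[t]]$, and let $\ord$ denote the order of vanishing at $t=0$, with $\ord 0=\infty$.
Letting $t$ act as $A$, we identify $V=\F_q^n$ with the quotient $\bigoplus_i R/t^{\lambda_i}R$ of $R^\ell$.
A matrix commuting with $A$ is an $R$-endomorphism of $V$, so it is induced by an $\ell\times\ell$ matrix over $R$.
Conversely, an $\ell\times\ell$ matrix $X$ over $R$ induces an endomorphism of $V$ exactly when $\ord X_{i,j}\ge\lambda_i-\lambda_j$ for all $i,j$.
It induces zero exactly when $\ord X_{i,j}\ge\lambda_i$ for all $i,j$.

Let $\widetilde C$ be the $\F_q$-space of all $X$ that induce elements of $C$.
It contains $tI$, which induces $A$.
Since $V/XV$ is a quotient of $R^\ell/XR^\ell$, the rank hypothesis gives
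\begin{equation}\label{eq:det}
\ord\det X=\dim R^\ell/XR^\ell\ge\dim V/XV\ge\ell-s\qquad\text{for all }X\in\widetilde C.
\end{equation}

Call the nested sets $T_a=\{a,\dots,\ell+1-a\}$, for $1\le a\le\ceil{\ell/2}$, the \emph{central intervals}.
Choose distinct powers of four $u_1,\dots,u_\ell$ which increase from the center outwards, so that $u_i<u_j$ whenever $i\in T_a$ and $j\notin T_a$.
Give the cell $(i,j)$ the \emph{weight} $u_i+2u_j$.
Distinct cells have distinct weights, and every cell in $T_a\times T_a$ is lighter than every cell outside it.

Let $g_{i,j}$ be the least value of $\ord X_{i,j}$ among those $X\in\widetilde C$ that vanish in all cells heavier than $(i,j)$.
Then
\begin{equation}\label{eq:g}
\max\{0,\lambda_i-\lambda_j\}\le g_{i,j}\le\lambda_i.
\end{equation}
Filter $\widetilde C$ by the heaviest cell allowed to be non-zero, and give $C$ the induced filtration.
The quotient belonging to the cell $(i,j)$ embeds in $t^{g_{i,j}}R/t^{\lambda_i}R$.
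Therefore
\begin{equation}\label{eq:dim}
\dim C\le\sum_{i,j}(\lambda_i-g_{i,j})=n\ell-\sum_{i,j}g_{i,j}.
\end{equation}

\begin{lem}\label{lem:perm}
If $\sigma$ is a permutation of a central interval $T$, then
\[\sum_{i\in T}g_{i,\sigma(i)}\ge\abs T-s.\]
\end{lem}

\begin{proof}
For each $i\in T$, choose $X^{(i)}\in\widetilde C$ whose heaviest non-zero entry lies in the cell $(i,\sigma(i))$ and has order $g_{i,\sigma(i)}$.
These matrices vanish outside $T\times T$.
Hence, for variables $z=(z_i)_{i\in T}$,
\[\Phi(z):=\det\Big(tI+\sum_{i\in T}z_iX^{(i)}\Big)\]
is $t^{\ell-\abs T}$ times the minor on $T\times T$, and has degree at most $\abs T$ in $z$.
Let $c\in R$ be the coefficient of $\prod_{i\in T}z_i$ in $\Phi$.
Every other monomial of $\Phi$ omits a variable, so
\[\sum_{z\in\{0,1\}^T}(-1)^{\sum_iz_i}\,\Phi(z)=\pm c.\]
By \eqref{eq:det}, it follows that $\ord c\ge\ell-s$.

We can also compute $c$ by expanding the minor.
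It equals $t^{\ell-\abs T}$ times a signed sum of products, each taking one entry from every $X^{(i)}$ and using each row and column of $T\times T$ once.
The cells in any such product have total weight $3\sum_{i\in T}u_i$, and so do the cells $(i,\sigma(i))$.
But $X^{(i)}$ vanishes in all cells heavier than $(i,\sigma(i))$.
So the only non-zero product is the one that takes the cell $(i,\sigma(i))$ from each $X^{(i)}$.
Thus $\ord c=\ell-\abs T+\sum_{i\in T}g_{i,\sigma(i)}$, and the lemma follows.
\end{proof}

\subsection{Dividing a band into permutations}
The \emph{graph} of a permutation $\sigma$ of $T$ is the set of cells $(i,\sigma(i))$ with $i\in T$.

\begin{lem}\label{lem:band}
Let $b$ be $\floor{\frac{\ell-1}2}$ or $\ceil{\frac{\ell-1}2}$.
The band $\{(i,j) : \abs{i-j}\le b\}$ in the $\ell\times\ell$ array is a disjoint union of at most $\ell$ graphs of permutations of central intervals.
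\end{lem}

\begin{proof}
Row $i$ and column $i$ of the band each have $b+1+\min\{i-1,\ell-i\}$ cells.
For each $a\ge2$, put $r=\abs{T_a}$ and shift $T_a$ cyclically by $\floor{r/2}$.
The graph of this shift lies on the diagonals $j-i=\floor{r/2}$ and $j-i=-\ceil{r/2}$.
As $r$ runs through $\ell-2,\ell-4,\dots$, these diagonals are distinct and lie in the band.

Remove these $\floor{\frac{\ell-1}2}$ graphs.
The index $i$ belongs to $T_a$ for exactly $\min\{i-1,\ell-i\}$ values of $a\ge2$, so $b+1$ cells remain in every row and column.
By K\H{o}nig's theorem that a regular bipartite graph splits into perfect matchings, the remaining cells split into the graphs of $b+1$ permutations of $T_1$.
In all, we have used $\floor{\frac{\ell-1}2}+b+1\le\ell$ graphs.
\end{proof}

\begin{exmp}
For $\ell=5$ and $b=2$, one such decomposition is
\[\begin{pmatrix}
\gamma&\beta&\alpha&\cdot&\cdot\\
\alpha&\gamma&\delta&\beta&\cdot\\
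\beta&\alpha&\varepsilon&\delta&\gamma\\
\cdot&\delta&\gamma&\alpha&\beta\\
\cdot&\cdot&\beta&\gamma&\alpha
\end{pmatrix}.\]
Here $\alpha$, $\beta$ and $\gamma$ permute $\{1,\dots,5\}$, while $\delta$ permutes $\{2,3,4\}$ and $\varepsilon$ permutes $\{3\}$.
\end{exmp}

\begin{proof}[Proof of Proposition \ref{prop:rank}]
Let $b$ and $b'$ be the two numbers in Lemma~\ref{lem:band}, in either order, so that $b+b'=\ell-1$.
The band $\abs{i-j}\le b$ has $\ell^2-b'(b'+1)$ cells.
We apply Lemmas~\ref{lem:perm} and~\ref{lem:band} inside the band, and \eqref{eq:g} outside it, to obtain
\[\sum_{i,j}g_{i,j}\ge\ell^2-b'(b'+1)-s\ell+\sum_{j-i>b}(\lambda_i-\lambda_j).\]
In the last sum, $\lambda_i$ has coefficient $\max\{0,b'+1-i\}-\max\{0,i-1-b\}$.

Average this inequality with the one in which $b$ and $b'$ are exchanged.
The coefficient of $\lambda_i$ becomes $\frac{\ell+1}2-i$.
Since $b(b+1)+b'(b'+1)=\floor{\ell^2/2}$, we get
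\[\sum_{i,j}g_{i,j}\ge\frac34\ell^2-s\ell+\frac{\ell-1}2\,n-\n(\lambda).\]
Now \eqref{eq:dim} gives
\begin{equation}\label{eq:square}
\dim C-\n(\lambda)-s\ell\le\frac{(\ell+1)n}2-\frac34\ell^2=\frac{n(n+6)}{12}-\frac{(n-3\ell)^2}{12}.
\end{equation}
The left-hand side is an integer, so it is at most $\nu(n)$.
As $\ell\le n$, we are done.
\end{proof}

\subsection{Exchanging the two matrices}
The last ingredient is a weak form of the minimum distance bound for Reed--Muller codes \cite{KLP}.

\begin{lem}\label{lem:rm}
If a polynomial of degree at most $d$ is non-zero at some point of $\F_q^N$, then it is non-zero on at least a fraction $q^{-d/(q-1)}$ of $\F_q^N$.
\end{lem}

\begin{proof}
Using $x^q=x$, it is enough to treat non-zero polynomials of degree less than $q$ in each variable.
We induct on $N$, the case $N=0$ being clear.
Let $e$ be the degree in $x_N$.
The coefficient of $x_N^e$ is non-zero on at least a fraction $q^{-(d-e)/(q-1)}$ of $\F_q^{N-1}$, and over each such point there are at most $e$ roots.
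Finally, $1-e/q\ge q^{-e/(q-1)}$, because the right-hand side is convex in $e$ and equality holds at $e=0$ and $e=q-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Put $s=\lfloor\sqrt{n/(q-1)}\rfloor$ and $\theta=q^{n/(q-1)}$.
Call $A\in\U_n$ \emph{good} if every element of $C_\U(A)$ has rank at most $\rank A+s$.
Let $G$ count the pairs $(A,B)\in\comm(\U_n)$ with $A$ good.
By Proposition~\ref{prop:rank}, Lemma~\ref{lem:count} and \eqref{eq:tableaux},
\[G\le\sum_{\lambda\vdash n}F_\lambda\,q^{\n(\lambda)+\nu(n)+sn}\le\sqrt{p(n)\,n!}\ q^{\binom n2+\nu(n)+sn}.\]

Let $P_r$ count the pairs $(A,B)\in\comm(\U_n)$ with $\rank A\ge r$.
By symmetry, it also counts those with $\rank B\ge r$.
Suppose that $\rank A\ge r$ and $A$ is not good.
Then some minor of size $r+s+1\le n$ is non-zero at a point of $C_\U(A)$.
By Lemma~\ref{lem:rm}, at least a fraction $1/\theta$ of the matrices $B\in C_\U(A)$ have rank $r+s+1$ or more.
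Summing over $A$, we find that
\[P_r\le G+\theta P_{r+s+1}.\]
Since $P_r=0$ for $r\ge n$, iteration gives
\[\abs{\comm(\U_n)}=P_0\le G\sum_{0\le j<n/(s+1)}\theta^j\le n\,G\,q^{\frac{n^2}{(q-1)(s+1)}}.\]
Both $sn$ and $\frac{n^2}{(q-1)(s+1)}$ are at most $n^{3/2}/\sqrt{q-1}$, so the theorem follows from \eqref{eq:burnside}.
\end{proof}

\section{Final Remarks}

\subsection{}
The middle expression in \eqref{eq:lagrange} is the dimension of the space $C(\mathbf G^\lambda)$ into which Soffer conjugates $C_\U(A)$; see \cite[Proposition~5.4 and Theorem~5.5]{Sof}.
In other words, $1+C(\mathbf G^\lambda)$ has the order of a Sylow subgroup of $C_{\GL}(A)$ in the defining characteristic.
This is why Lagrange's theorem loses nothing against the longer construction.

The numbers $g_{i,j}$ of Section~\ref{sec:sharp} form a gap array in Soffer's sense, and \eqref{eq:dim} parallels his dimension formula.
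They record only leading entries, however, and we use none of his results about gap arrays.

\subsection{}
Lim \cite{Lim1} conjectures that $\kk(U_n(q))\sim K_nq^{\nu(n)}$ as $q\to\infty$, where $K_n=n/\gcd(n,6)$ for $n\ne7$, and $K_7=8$.
We do not determine the leading coefficient.
The right-hand side of \eqref{eq:square} also appears in Lim's proof of an extremal theorem on $3$-noncrossing set partitions with $\ell$ parts \cite[Lemma~3.3]{Lim2}.
It would be interesting to compare the cases of equality.

\subsection{}
Higman's conjecture that $\kk(U_n(q))$ is a polynomial in $q$ remains open.
Pak and Soffer \cite{PS} verified it for $n\le16$, and their polynomials have degree $\nu(n)$.
By Corollary~\ref{cor:sharp}, the degree must be $\nu(n)$ for every $n$ for which the conjecture holds.

\end{document}
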